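\documentclass{amsart}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{hyperref}

\title[Contracting geodesics without acylindrical hyperbolicity]{Groups quasi-isometric to CAT(0) spaces with contracting geodesics need not be acylindrically hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\begin{abstract}
A group that acts geometrically on a CAT(0) space with non-empty contracting boundary is either virtually cyclic or acylindrically hyperbolic.
We show that this fails for groups that are only quasi-isometric to such a space.
We construct a finite 2--complex whose universal cover is bi-Lipschitz equivalent to a proper CAT(0) complex with a strongly contracting geodesic, and whose fundamental group has no unbounded quasimorphism.
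\end{abstract}
\maketitle

\section{Introduction}
The contracting boundary of Charney and Sultan \cite{CS} records the hyperbolic directions in a CAT(0) space, and quasi-isometries preserve it.
They do not preserve the way in which the rest of the space projects to these directions.
Cashen \cite{Cas} showed, by means of a logarithmic spiral, that a quasi-isometry can be discontinuous on the contracting boundary with the Gromov product topology.
Vest \cite{Ves} adapted the example to show that quasi-isometries need not descend to the curtain model.
These spaces are far from homogeneous, and Cashen asked whether the pathology persists in the presence of a cocompact group.

The question matters because projections are the usual route from contracting geodesics to algebra.
Suppose a group acts geometrically on a CAT(0) space with non-empty contracting boundary, and is not virtually cyclic.
Then it has an infinite dimensional space of homogeneous quasimorphisms \cite{BF09}, and it is acylindrically hyperbolic \cite{Sis,Osi}.
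One would like these conclusions to follow from the large scale geometry of the group alone.
There are positive results under hierarchical hypotheses.
Abbott and Incerti-Medici \cite{AI} prove continuity at infinity for equivariant quasi-isometries of cube complexes with factor systems.
Goldsborough, Hagen, Petyt, and Sisto \cite{GHPS} prove that a group quasi-isometric to a well-behaved, acylindrically hyperbolic, hierarchically hyperbolic group is acylindrically hyperbolic, and they ask about the CAT(0) case.

We show that CAT(0) geometry does not suffice: spirals can be built into a finitely presented group so thoroughly that both conclusions fail.

\begin{theorem}
There is a finite aspherical 2--complex, with fundamental group $G$ and universal cover $X$, such that:
\begin{enumerate}
\item $X$ has a proper, piecewise Euclidean CAT(0) metric with finitely many shapes of cells. The group $G$ acts by uniformly bi-Lipschitz homeomorphisms and is quasi-isometric to $X$.
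\item Some element of $G$ acts by an isometry with a strongly contracting axis. In particular, this element is Morse.
\item $G$ surjects onto $\mathrm{SL}_3(\Z)$, and every quasimorphism on $G$ is bounded.
\end{enumerate}
\end{theorem}

By (3) and \cite{BF02,Osi}, the group $G$ is neither virtually cyclic nor acylindrically hyperbolic.
It therefore has no proper isometric action with a strongly contracting element on any geodesic space \cite{BBF}, so the defect cannot be repaired by changing the model.

Groups that have Morse elements but are neither virtually cyclic nor acylindrically hyperbolic were found by Ol'shanskii, Osin, and Sapir \cite{OOS}.
Abbott and Zbinden \cite{AZ} recently found one with the Morse local-to-global property, answering \cite[Question~5]{RST}.
Those groups are defined by infinitely many graded small cancellation relators.
Our group has a finite classifying space, is combable, and satisfies a quadratic isoperimetric inequality.
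It is also Morse local-to-global, since CAT(0) spaces have this quasi-isometry invariant property \cite{RST}.

Here is the idea.
We arrange that every word of length $n$ in certain letters is the inner boundary of a flat sheet of angle comparable to $n$.
We then arrange that the angle of a sheet can be halved at the cost of a bounded amount of topology, so that quasimorphisms grow at most like $\log n$.
The Gauss--Bonnet formula forbids this for an invariant metric of non-positive curvature.
In a non-amenable cover, however, the surplus angle can be carried off to infinity along logarithmic spirals.

Disposing of a surplus in this way goes back to Block and Weinberger \cite{BW}.
A related gap between a complex and its universal cover underlies the weakly bounded cohomology classes of Frigerio--Sisto \cite{FS} and Ascari--Milizia \cite{AM}.
We also borrow level sets in unions of tori from Bestvina--Brady and Dicks--Leary \cite{BB,DL}, the storage of counters in prime exponents from Minsky \cite{Min}, and Wise's non-positively curved form of the Rips construction \cite{Rip,Wis}.

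\section{Flat complexes and their corner graphs}\label{sec:flat}
A geodesic is \emph{strongly contracting} if the balls disjoint from it have closest point projections of uniformly bounded diameter.
A \emph{quasimorphism} is a real function $\varphi$ on a group such that $\varphi(gh)-\varphi(g)-\varphi(h)$ is bounded.
It is at bounded distance from a \emph{homogeneous} one, satisfying $\varphi(g^l)=l\varphi(g)$ for $l\in\Z$, and homogeneous quasimorphisms are conjugation invariant \cite{Cal}.
The \emph{girth} of a metric graph is the least length of an embedded cycle.
A simply connected, piecewise Euclidean 2--complex with finitely many shapes is CAT(0) if its vertex links have girth at least $2\pi$ \cite[II.5]{BH}.

Take a disjoint union of circles and closed flat surfaces, remembering only their affine structures.
In each surface choose finitely many simple closed geodesics, called \emph{seams}, no three of which pass through one point.
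Attach each seam to one of the circles by an affine covering map.
We call the result a \emph{flat complex}.
A \emph{metric} on it is a choice of flat metrics on the circles and surfaces, compatible with their affine structures, that makes the attaching maps local isometries.
A finite flat complex can be cut into convex polygons, and we give its covers the induced cell structure.

The \emph{corner graph} has an edge for each point at which two seams cross.
This edge joins the two points of circles to which the crossing is attached.
Given a metric, its length is the non-obtuse angle between the seams.
Two points of circles are identified in the complex exactly when they are connected in the corner graph.

\begin{proposition}\label{prop:link}
If the corner graph has girth at least $2\pi$ then so does every link.
The distance in a link between directions along circles is at least the distance between the corresponding points of the corner graph.
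\end{proposition}
\begin{proof}
A point $z$ of a circle gives two directions $z^\pm$.
Each point of a seam attached to $z$ contributes to the link a round circle of length $2\pi$ in which $z^\pm$ are antipodal.
If this point is a crossing, also attached to $z'$, then $z'^\pm$ is a second antipodal pair in the same round circle.
Thus there is a 1--Lipschitz map from the link to the corner graph taking $z^\pm$ to $z$.
This proves the second statement.

If the image of an embedded cycle of the link contains a cycle, then its length is at least $2\pi$.
Otherwise it lies over a tree.
The part of the link over a tree is obtained by successively gluing round circles, each along an antipodal pair, to a pair of points at distance $\pi$.
Such a gluing preserves distances in both parts and creates no cycle shorter than $2\pi$.
\end{proof}

\subsection*{Scaled copies}
Let $D$ be a triangulated disc, with an odd positive \emph{modulus} $p_v$ at each vertex. Define:
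\[T(D,p):=\Bigl\{x\in\prod_v\R/2p_v\Z \Bigm| \operatorname{supp}x\text{ is a simplex of }D,\ \sum_v x_v\equiv 1 \bmod 2\Bigr\}\]
This is a flat complex.
Over each triangle lies a finite union of tori, over each edge a finite union of circles, and over the vertex $v$ a set of $p_v$ points, indexed by the residue of $x_v$ modulo $p_v$.
The corner graph has one copy of the link of $v$ in $D$ for each point over $v$.
For each odd $N>0$, multiplying barycentric coordinates by $N$ defines a map $D\to T(D,p)$, the \emph{copy of size $N$}.
A piecewise Euclidean metric on $D$ induces a metric on $T(D,p)$ for which this map multiplies lengths by $N$.
All our triangles will be non-obtuse, so the edge lengths in the corner graph are their angles.

A \emph{standard circle} is a copy of $\R/2\Z$.
For odd $N$, its \emph{arc of size $N$} is the image of $[0,N]$, a path from $0$ to $1$.
Suppose $uv$ is an oriented edge of $D$ with $p_u=p_v$.
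The circles over it are indexed by $x_u+x_v$ modulo $p_u$, and each contains one point over $u$ and one over $v$.
To attach one of them to a standard circle \emph{with factor $a$}, for $a$ odd, means to use the map $x\mapsto ax_v$.
The two points then go to $0$ and $1$, and the edge $uv$ of a copy of size $N$ goes to the arc of size $aN$.

\subsection*{Blocks}
Let $p_1,p_2,p_3>1$ be odd and pairwise coprime, and write $\{i,j,k\}=\{1,2,3\}$.
Let $q_i$ be an odd positive multiple of $p_i$ that is prime to $p_jp_k$.
For a triangle $\Delta$, whose side $i$ is opposite its vertex $i$, put:
\[T^+:=T\bigl(\Delta,(p_2p_3,\,p_1p_3,\,p_1p_2)\bigr),\qquad T^-:=T\bigl(\Delta,(p_1,p_2,p_3)\bigr)\]
Use coordinates $y$ on $T^+$ and $x$ on $T^-$.
Over side $i$ there is one circle in $T^-$.
In $T^+$ there are $p_i$ circles, indexed by the residue $\rho$ of $y_j+y_k$ modulo $p_i$.
Attach the circle of $T^-$ to the one with $\rho=0$ by $(y_j,y_k)=(q_ix_k,q_ix_j)$.

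Orient side $i$, say from $j$ to $k$.
For $\rho\ne0$, choose an odd multiple $N$ of $p_jp_k$ with $N\equiv\rho\bmod p_i$.
The circle with index $\rho$ is parameterized by $(y_j,y_k)=(N-t,t)$ for $t\in\R/2p_1p_2p_3\Z$.
Attach it to a new standard circle $S_{i,\rho}$, called a \emph{port}, by $t\mapsto t/p_jp_k$.
The resulting flat complex is a \emph{block}, with moduli $p_i$ and \emph{weights} $q_i$.

A metric on the block is given by a triangle with sides $\ell_i$ for $T^+$, which we call the \emph{shape} of the block, and the triangle with sides $q_i\ell_i$ for $T^-$.
Assume both are acute, with angles $\omega_i^+$ and $\omega_i^-$, and put $\theta_i:=\omega_i^--\omega_i^+$.
Regard side 1 of the shape as horizontal.
The \emph{flux} $f_i$ of side $i$ is the length of its horizontal projection divided by the height of the triangle.
Thus $f_2=\cot\omega^+_3$, $f_3=\cot\omega_2^+$, and $f_1=f_2+f_3$.

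\begin{proposition}\label{prop:block}
A block has the following properties.
\begin{enumerate}
\item The components of its corner graph are: one cycle of length $2\pi$; for each $i$ and $\rho\neq0$, a path of length $\pi+\theta_i$ from $1\in S_{i,q_j\rho}$ to $0\in S_{i,q_k\rho}$; and single edges joining non-integer points of ports.
\item Let $m\geq2$, and let $N$ be odd and divisible by no $p_i$. There is a map from a triangle to the block, the \emph{large triangle with parameters $(m,N)$}, whose side $i$ consists of $m$ segments, indexed by $0\le b<m$. Put $N_b:=Nq_j^{m-1-b}q_k^b$. Segment $b$ lies in $S_{i,N_b}$, and for $0<b<m-1$ it is the arc of size $N_b/p_jp_k$.
\item Suppose the shape ranges over a compact set of acute triangles, and $\log(q_1/q_j)=\delta+O(\delta^2)$ for $j=2,3$. Then $\theta_1=\delta f_1+O(\delta^2)$, and $\theta_j=-\delta f_j+O(\delta^2)$ for $j=2,3$.
\end{enumerate}
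\end{proposition}
\begin{proof}
A crossing of $T^+$ over vertex $j$ has a residue modulo $p_i$ and one modulo $p_k$.
These are the indices of the circles over sides $i$ and $k$ on which it lies.
Consider the crossing of $T^-$ over vertex $i$ with residue $\rho$.
Along side $k$ it is attached to the crossing of $T^+$ over $j$ with residues $q_k\rho$ modulo $p_i$ and $0$ modulo $p_k$.
The same holds with $j$ and $k$ exchanged.
So the six crossings whose residues all vanish form a cycle, of length $\sum\omega_i^++\sum\omega_i^-=2\pi$.
For $\rho\neq0$ we get a path of length $\omega_j^++\omega_i^-+\omega_k^+=\pi+\theta_i$.
The crossings of $T^+$ with two non-zero residues remain.

In a port over side $i$, the crossings over $j$ go bijectively to $\frac2{p_k}\Z/2\Z$, and the one with residue $0$ modulo $p_k$ goes to $0$.
The crossings over $k$ go bijectively to the disjoint set $1+\frac{2}{p_j}\Z/2\Z$, and the one with residue $0$ modulo $p_j$ goes to $1$.
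This proves (1).

Subdivide the triangle $\{z\in\R_{\ge0}^3\mid\sum z_i=m\}$ along the lines $z_i\in\Z$.
For $z\in\Z_{\geq0}^3$ write $q^z:=\prod q_i^{z_i}$.
If $\sum z_i=m-1$, map the small triangle with $i$-th vertex $z+e_i$ to the copy of size $Nq^z$ in $T^+$.
If $\sum z_i=m-2$, map the small triangle with $i$-th vertex $z+e_j+e_k$ to the copy of size $Nq^z$ in $T^-$.
Side $i$ of the latter is side $i$ of the triangle indexed by $z+e_i$, with its ends exchanged, so the maps agree.
This proves (2).

Up to scale and an error $O(\delta^2)$, the triangle for $T^-$ comes from that for $T^+$ by multiplying side 1 by $1+\delta$.
Differentiating the law of cosines gives (3).
\end{proof}

\subsection*{Bands}
Consider a triangulation of the strip $\R\times[0,1]$ that is invariant under a shift, and in which no triangle has two boundary edges.
Orient the boundary edges in the direction of the shift.
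Suppose each orbit of boundary edges is assigned a standard circle.
Suppose also that the boundary edges are assigned sizes, up to a common factor, such that their ratios are quotients of odd integers and the shift multiplies them by a constant $\mu$.

Give each triangle the size of its boundary edge or, if it has none, of some boundary edge.
Orient each interior edge, and give it a size that is an odd multiple of the sizes of both adjacent triangles.
Make these choices equivariantly.
Take a torus $T(\Delta,1)$ for each orbit of triangles and a new standard circle for each orbit of interior edges.
Attach each side with factor equal to the size of the edge divided by that of the triangle.
We call the result a \emph{band}.

A band adds to the corner graph the link of one vertex of the strip from each orbit.
A piecewise Euclidean metric on the strip that is multiplied by $\mu$ under the shift gives a metric on the band, by dividing each cell by its size.
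If the common factor is such that the boundary sizes along some stretch of the strip are odd integers, then that stretch, less a bounded number of triangles at its ends, maps to the band.
Under this map every edge goes to the arc of its size.

\section{Flat sheets over arbitrary words}\label{sec:sheets}
We first trade an arbitrary word for a path of arcs whose sizes form a geometric progression.
Put $\gamma:=\arccos(1/3)$, and note that $\gamma>\pi/4$.

\begin{proposition}\label{prop:sheets}
Let $Q_0$, $Q_1$, $\Pi$ be positive integers prime to $6$, with $5\mid Q_0$, $7\nmid Q_0$, $7\mid Q_1$, and $3\le Q_0/Q_1\le 3.03$.
There is a finite flat complex $Z$ with a metric, a vertex $o$, loops $c_0,\dots,c_{100}$ at $o$ of equal length, and standard circles $E_0$, $E_1$, such that:
\begin{enumerate}
\item The corner graph has girth at least $2\pi$.
\item $c_i=e_i^{-1}e_i'$, where the $e_i$ and $e'_i$ are arcs of size 1 in distinct standard circles. In the corner graph, the endpoints of these arcs are pairwise at least $\pi$ apart, and their terminal points are pairwise at least $3\pi/2$ apart.
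\item Let $w$ be a positive word of length $n/2$ in $c_1,\dots,c_{100}$. There are an integer $N\equiv1\bmod 2\Pi$ and paths $L$, $L'$ such that $w\simeq L\tau_0L'$ and $c_0^{n/2}\simeq L\tau_1L'$. Here $\tau_u$ is the concatenation of the arcs in $E_u$ of sizes $NQ_0^jQ_1^{n-j}$, for $0\le j<n$.
\end{enumerate}
\end{proposition}
\begin{proof}
In the universal cover of the punctured plane, let $R_j$ be the ray at angle $j\gamma$, for $0\le j\le n$.
We will mark points on these rays so that, in order of increasing radius, the marked points of $R_{j-1}\cup R_j$ alternate between the two rays, with successive radii in ratios belonging to $[3,4]$.
Joining successive points by \emph{chords} gives a strip of triangles, the $j$-th \emph{column}.
The union of the columns is a \emph{sheet}.

Each triangle is similar to one with vertices $1$, $\rho e^{i\gamma}$, $\rho\rho'$, where $\rho,\rho'\in[3,4]$.
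It is non-obtuse, since $\rho\cos\gamma\ge1$, $\rho'>\cos\gamma$, and $\rho+\rho'>(1+\rho\rho')\cos\gamma$.
Define the \emph{value} of a chord to be the radius of its inner endpoint.
A chord of ratio 3 makes angles $\pi/2$ and $\pi/2-\gamma$ with the inward radial direction at its inner and outer endpoints, respectively.

\medskip
\emph{The program.}
Choose distinct primes $\alpha,\beta\equiv1\bmod6\Pi$ not dividing $Q_0Q_1$, and put $P:=81\alpha\beta^2Q_0Q_1^2$.
The following program has counters $A$ and $B$, initially zero.
It runs in stages, and each stage has a \emph{factor}.
\begin{itemize}
\item \emph{Guess}: increase $A$ by 1, with factor $\alpha$. Do this some number $A_0\geq1$ of times.
\item \emph{Pour}: decrease $A$ by 1 and increase $B$ to the next integer not divisible by 102. The factor is $\beta/\alpha$ or $\beta^2/\alpha$, according as $B$ increases by 1 or 2. Repeat until $A=0$. The residue of $B$ modulo 102, in $\{1,\dots,101\}$, is the current \emph{digit}.
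\item \emph{Halt}: if the digit is 101, perform one last stage, with factor $1/27$.
\item \emph{Read}: otherwise, perform one stage that fixes the counters. The $l$-th reading has factor $Q_1$ on $R_j$ for $j<l$, and factor $Q_0/3$ for $j\ge l$.
\item \emph{Return}: increase $A$ and decrease $B$ by 1, with factor $\alpha/\beta$. Repeat until $B=0$, and then go back to pouring.
\end{itemize}

Every finite sequence of digits whose only 101 is its last term arises from some $A_0$, as for the parity sequences of \cite{Ter}.
Indeed, for $1\le d\le101$, one round takes $A=101x+d$ to $F(A):=102x+d$ and produces the digit $d$.
Adding $101^ly$ to $A_0$ does not change the first $l$ digits, and adds $102^ly$ to $F^l(A_0)$.
So the next digit can be chosen freely.

Given $w=c_{i_1}\cdots c_{i_{n/2}}$, run the program with digits $i_1,i_1,\dots,i_{n/2},i_{n/2},101$.
There are then $n$ readings.

\medskip
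\emph{The sheets.}
Fix a large integer $h$.
For each factor choose an integer congruent to $1$ modulo $2P\Pi$, the same for the two reading factors, whose product $\lambda$ with the factor lies in $[11^h,1.03\cdot11^h]$.
On $R_j$, first mark the radii $3^t$ with $0\le t\le j+3$ and $t\equiv j+3\bmod 2$.
At each stage, if $r$ is the last radius marked on $R_j$, mark the $h$ further radii $r\lambda/11^{h-1},\dots,r\lambda/11,r\lambda$.

Between stages, after $l$ readings, the last radius on $R_j$ is
\begin{equation}\label{eq:radius}
\xi\,\alpha^A\beta^B\,3^{j+3-\min(l,j)}\,Q_0^{\min(l,j)}\,Q_1^{\max(l-j,0)}
\end{equation}
where $\xi\equiv1\bmod 2P\Pi$ does not depend on $j$.
So the ratio of the last radii on $R_j$ and $R_{j-1}$ is 3 before the $j$-th reading and $Q_0/Q_1$ after it.
All successive ratios in a column therefore lie in $[3,3.03]$ or in $[11/3.03,\,11.33/3]$, as required.
After halting, the last radius on $R_j$ is $NQ_0^jQ_1^{n-j}$, with $N\equiv1\bmod2\Pi$.

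Cut column $j$ into \emph{cells} along chords.
Its initial $j+2$ triangles form a \emph{first} cell, followed by \emph{idle} cells of two triangles each.
The first cell has three triangles if $j$ is odd and two if $j$ is even.
After that, each stage gives one cell.
The cell given by the $j$-th reading is called an \emph{erase} cell rather than a read cell.
The values of all cutting chords are odd integers.

We use two copies of the sheet, and label their columns.
In the first copy, column $j$ is labelled by the $j$-th digit up to and including its erase cell, and by a blank $*_0$ afterwards.
In the second copy, it is labelled by $0$ and then by a blank $*_1$.
The \emph{type} of a cell records its kind (first, idle, guess, pour, halt, read, erase, or return), its number of triangles, its label, and the residue of $B$ modulo 102 at its start.
As $w$ varies, finitely many types occur, and each determines the cell up to similarity.

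\medskip
\textbf{Claim:}
At a chord between two cells, the value modulo $P$ and the type of the outer cell determine the type of the inner cell.
Conversely, the value modulo $P$ and the inner type determine the outer type, apart from a choice between idle and guess, or between guess and pour.
\medskip

By (\ref{eq:radius}), the value modulo $P$ shows whether $A=0$, whether $B$ is $0$, $1$, or larger, and, through divisibility by 5 or 7, whether a reading has occurred.
Just before a reading, a column that is not blank is about to be erased if and only if its value is not divisible by 81.
These facts give the second statement.

For the first, we list the predecessors.
An idle cell, or a guess with $A=0$, follows an idle cell if the value is divisible by 81.
Otherwise it follows a first cell, identified by the value 9 or 27.
Any other guess follows a guess.
A pour with $B=0$ follows a return if a reading has occurred, and a guess if not.
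Any other pour, and any halt, read, or erase cell, follows a pour.
That pour increased $B$ by 2 exactly when now $B\equiv1\bmod 102$ and $B>1$.
A return with $A>0$ follows a return.
A return with $A=0$ follows an erase cell if the column is blank and the value is not divisible by $Q_1^2$, and a read cell otherwise.
The erased label is the current digit if the blank is $*_0$, and is $0$ if the blank is $*_1$.
This proves the Claim.

\medskip
\emph{The complex.}
For a cell of a given type, the values of the inner and outer chords are $a\nu$ and $b\nu$, where $a$ and $b$ are coprime odd integers depending only on the type, and $\nu$ is an odd integer.
Let $D$ be the cell scaled by $1/\nu$.
Take one copy of $T(D,p)$ for each type, with modulus $P/\gcd(P,a)$ at the ends of the inner chord, $P/\gcd(P,b)$ at the ends of the outer chord, and 1 elsewhere.
The circles over each of these two chords then correspond to the possible residues of its value modulo $P$.
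As exceptions, use modulus 1 on the inner chord of a first cell and on the outer chord of a halt cell.

Orient all edges outward.
Attach each inner circle with factor $a$, and each outer circle with factor $b$, to a standard circle of its own.
Identify two of these standard circles whenever they correspond to the two sides of a chord in some sheet.

Finitely many ratios occur between consecutive radii on a ray.
Take a \emph{radial} standard circle for each.
Choose an odd $W$ such that $Wr/\nu$ is an odd integer for every radius $r$ in every cell.
Attach the circles over a radial edge with inner radius $r$ to the radial circle for its ratio, with factor $Wr/\nu$.
This defines $Z$, and the metrics on the pieces agree along the circles.

Mapping each cell to its copy of size $\nu$ maps every sheet to $Z$.
A cutting chord goes to the arc whose size is its value, and a radial edge goes to the arc of size $Wr$.
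Let $e_i$ and $e_i'$ be the images of the inner chords of the first cells with label $i$ and with three and two triangles, respectively.
Let $E_u$ be the outer standard circle of the unique halt type with label $*_u$.
The two copies of a sheet have the same images of $R_0$ and $R_n$.
This proves (3).

Assign to each point of the corner graph a \emph{level} in $[0,\pi]$: the angle, at the corresponding end of an edge of a cell, between that edge and the inward radial direction.
The length of an edge of the corner graph is the difference of the levels of its ends.
At a point belonging to a chord, descending edges come from the triangle on the inner side of the chord, and ascending edges from the triangle on the outer side.
By the Claim, such a point has at most one descending edge.
It has at most one ascending edge, unless it lies at one of the choices in the Claim.

At a choice the chord has ratio 3, so the level is at most $\pi/2$.
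Each ascending path from such a point runs without branching through one or two triangles of the outer cell to a radial circle.
Different options lead to different radial circles, since the first radial ratios of idle, guess, and pour cells are distinct.

Now consider an embedded cycle.
Its local maxima have level $\pi$, and its local minima have level at most $\pi/2$.
If it has two or more local minima then its length is at least $2\pi$.
If it has only one then that minimum is not at a choice, so it has level 0, and the length is $2\pi$.
This proves (1).

Each endpoint of an arc $e_i$ or $e_i'$ is a leaf of the corner graph.
It is joined by an unbranched path to the point $0$ of the radial circle of ratio 9.
The path has length $\pi/2$ for an initial point and $\pi/2+\gamma$ for a terminal point.
So all these points define one vertex $o$, and (2) holds.
\end{proof}

\section{Spirals}\label{sec:spirals}
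Next we cap off the paths $\tau_0$ and $\tau_1$ using about $\log n$ discs.
The enlarged complex will be given a metric only after passing to a cover.

\begin{proposition}\label{prop:spirals}
Let $\Gamma$ be a group with a non-abelian free subgroup.
There are a complex $Z$ as in Proposition~\ref{prop:sheets}, a finite flat complex $Y_0\supset Z$, and a regular $\Gamma$--cover $\hat Y_0$, possibly disconnected and trivial over $Z$, such that:
\begin{enumerate}
\item $\hat Y_0$ has a metric with finitely many shapes that extends the metric on each copy of $Z$. Statements (1) and (2) of Proposition~\ref{prop:sheets} hold in its corner graph.
\item Every homogeneous quasimorphism $\varphi$ on $\pi_1(Y_0,o)$ satisfies $\varphi(g)=l\varphi(c_0)$ for every positive word $g$ of length $l$ in $c_1,\dots,c_{100}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Cut the cylinder $(\R/2\Z)\times[0,2]$ into four unit squares, and cut these by parallel diagonals.
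Write $v_{iu}$ for the vertex $(u,i)$.
There are two rows, numbered 0 and 1, of four triangles each.
A triangle is \emph{upright} if its horizontal side is at the bottom, and \emph{inverted} otherwise.
We call its other two sides \emph{slanted}.

Let $\mathcal G$ be the dual graph of the triangulation, after identifying the top of the cylinder with the bottom.
It has twelve edges.
Direct them from upright to inverted triangles across slanted sides, and from inverted to upright triangles across horizontal sides.
The two edges that go from the top of the cylinder to the bottom have \emph{degree} $d=2$, and the others have degree $d=1$.

\medskip
\textbf{Claim:}
There are $\Lambda>0$ and an assignment of acute triangles, from a finite set, to the vertices of the universal cover of $\mathcal G$, with the following properties.
If an edge of degree $d$ goes from a side $e$ to a side $e'$, then their fluxes satisfy $f(e')>d\,f(e)$.
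Their lengths satisfy $|e'|=|e|$ if $d=1$, and $|e'|=\Lambda|e|$ if $d=2$.
The bases of upright triangles over row 0 have flux greater than $1/3$.
\medskip

The rows lift to disjoint lines, and collapsing these lines gives a tree.
Choose a root for this tree.
Start with $\Lambda=3$, and put $(H,y):=(12,5)$ for lines over row 0 and $(H,y):=(10,3)$ for lines over row 1.
In each line, all triangles will have height $H$.
All horizontal sides will have length $y$, except the one facing the parent line, whose length $x$ is dictated by the Claim.
Thus $x$ is 9 for a base and 3 for a top side over row 0, and it is 5 for a base and $5/3$ for a top side over row 1.
In the root line take $x=y$.
In all cases $x<2y$.

Give both slanted sides of the exceptional triangle horizontal projection $x/2$.
Moving away from it in either direction, give the slanted sides projections $y-x/2$ and $x/2$ alternately.
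These triangles are acute and satisfy the length conditions.
The flux conditions hold across horizontal sides, since $1/10>1/12$ and $3/12>2/10$.
Across slanted sides the fluxes are equal.
Bases over row 0 have flux at least $5/12$.

Now keep the lengths of the slanted sides, multiply the top sides of inverted triangles by $1+\eta$, and divide the bases of upright triangles by $1+\eta$.
Inverted triangles become lower and upright triangles become higher, so the flux now strictly increases across slanted sides.
Restore the length conditions by scaling the lines over row 1 by $(1+\eta)^2$ and taking $\Lambda=3(1+\eta)^{-4}$.
For small $\eta>0$ the other conditions persist.
This proves the Claim.

\medskip
\emph{The weights.}
Let $\epsilon>0$ be small.
How small, and all constants implied by $O(\cdot)$, will depend only on the data in the Claim.
Choose a prime $p>17$ with $K:=(p-1)/2\geq2\epsilon^{-3}$.
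Choose positive integers $a_0$, $a_1$, $a$, $a'$, $q_{10}$, $q_{11}$ that are congruent to 1 modulo each of $2,3,5,7,13,17,p$, with these exceptions:
\[5\mid a_0,\qquad 7\mid a_1,\qquad 13p\mid q_{10},\qquad 17p\mid q_{11},\qquad p\mid a',\]
and $a_0$ is a primitive root modulo $p$.
By taking $a_1$ large we can make the ratios $a_0/a_1$, $q_{1u}/a_1^2$, $a/a_1$, and $a'/a_1$ as close as we like to any given positive numbers.
Put $q_{0u}:=a_u^2$, $q_{2u}:=aa_u$, and $Q_u:=q_{0u}^K$, and arrange that:
\[3\le Q_0/Q_1\le3.03,\qquad \log(q_{iu}/q_{01})=i\epsilon+O(\epsilon^2),\qquad a'/a_1=2/\Lambda+O(\epsilon)\]
The ratio $\mu_0:=q_{00}/q_{01}$ satisfies $0<\log\mu_0<\epsilon^3$, and it has order $K$ modulo $p$.
Let $Z$ be given by Proposition~\ref{prop:sheets}, with $\Pi:=5\cdot7\cdot13\cdot17\cdot p$.

\medskip
\emph{The complex.}
Take a block for each of the eight triangles, with side 1 horizontal.
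The weight at $v_{iu}$ is $q_{iu}$.
The modulus is 5 at $v_{00}$ and $v_{20}$, 7 at $v_{01}$ and $v_{21}$, 13 at $v_{10}$, and 17 at $v_{11}$.
As an exception, in the two upright blocks $U_0$, $U_1$ of row 0, multiply the modulus of the apex by $p$.
Orient the horizontal sides from $v_{i1}$ to $v_{i0}$, and orient each slanted side in the same way in its two triangles.

Suppose $n=2^r$ with $r\geq1$, and $N\equiv1\bmod2\Pi$. For $0\le t\le r$ put:
\[m_t:=Kn/2^t,\qquad N^{(0)}:=N,\qquad N^{(t+1)}:=N^{(t)}a^{m_t-1}a'\]
\emph{Storey} $t$ consists of the eight large triangles with parameters $(m_t,N^{(t)})$.
Their sides lie in the ports with residue 1, except for the bases of $U_0$ and $U_1$.
These bases have residue 1 modulo 13 or 17.
Modulo $p$, segment $b$ of such a base has residue $\mu_0^b$ in storey 0, and residue $0$ in the other storeys.

We attach three kinds of bands.
In each case the ports, and the ratios of the sizes, do not depend on $n$, $N$, or $t$.

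For an edge of $\mathcal G$ of degree 1, use a strip consisting of a single row of equilateral triangles.
Its lower and upper edges in period $b$ are assigned the ports and sizes of segment $b$ of the tail side and of the head side, in one storey.

For an edge of degree 2, use the strip $\R\times[0,23]$ with period 20.
Put $I:=(5,7)$, $I':=(15,11)$, and $V:=(5,23)$.
One period consists of the five triangles
\begin{gather*}
\{(0,0),(10,0),I\},\quad \{(10,0),(20,0),I'\},\quad \{I',V,(25,23)\},\\
\{(10,0),I,I'\},\quad \{I,I',V\},
\end{gather*}
and the mirror images of the last two in the vertical line through $I'$.
All seven are acute.
The lower edges in period $b$ are assigned segments $2b$ and $2b+1$ of the tail side in storey $t$.
The upper edge is assigned segment $b$ of the head side in storey $t+1$.
Writing $m=m_t$, the numbers of Proposition~\ref{prop:block}(2) for lower segment $2b$ and upper segment $b$ are:
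\begin{equation}\label{eq:halve}
N^{(t)}a^{m-1}a_0^{2b}a_1^{m-1-2b}\qquad\text{and}\qquad N^{(t+1)}a_0^{2b}a_1^{m-2-2b}
\end{equation}
The second divided by the first is the constant $a'/a_1$.

Finally, for $u=0,1$, attach a \emph{fan} from $E_u$ to $U_u$.
Its lower edge $z_jz_{j+1}$ is assigned the arc of $E_u$ of size $NQ_0^jQ_1^{n-j}$.
Its upper edge $z'_bz'_{b+1}$ is assigned segment $b$ of the base of $U_u$ in storey 0.
Triangulate by joining $z_j$ to $z'_b$ for $Kj\le b\le Kj+K$.
One period has one lower edge and $K$ upper edges, the latter in $K$ distinct ports.
The shift multiplies all sizes by $\mu_0^K=Q_0/Q_1$.

To every circle of the complex built so far, attach a flat Klein bottle along a simple closed geodesic that is conjugate to its inverse.
This adds no crossings.
The result is $Y_0$.

Choose elements $g_e\in\Gamma$, one for each edge $e$ of $\mathcal G$, that freely generate a free subgroup.
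To form $\hat Y_0$, take a copy of every piece for each $g\in\Gamma$.
Glue as before within each copy, except that the upper boundary of the $g$--copy of the band of $e$ goes to the $gg_e$--copy of its port.
No component of the corner graph meets both boundaries of such a band, so each component lifts isomorphically, and $\hat Y_0$ is a regular $\Gamma$--cover.
Its blocks and bands, apart from the fans, are arranged along a disjoint union of copies of the universal cover of $\mathcal G$.

\medskip
\emph{The metric.}
Apply the Claim to each of these trees.
Consider a band of degree $d$ from a side $e$ to a side $e'$.
Its constant $\mu$ satisfies $\log\mu=O(\epsilon)$.
Scale its strip to have period 1, and regard it as a subset of $\mathbb C$. Put:
\[\vartheta:=\tfrac{\epsilon}{2}\bigl(d\,f(e)+f(e')\bigr),\qquad \zeta:=\log\mu-\sqrt{-1}\,\vartheta\]
Move the vertices by $z\mapsto(\exp(\zeta z)-1)/\zeta$ and join them by straight segments.
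The strip now winds along a logarithmic spiral, and the shift is a similarity of ratio $\mu$.
The triangles change shape by $O(\epsilon)$, so they remain acute.
The angle sum is $2\pi$ at interior vertices, $\pi+\vartheta/d$ at lower vertices, and $\pi-\vartheta$ at upper vertices.

Each side of a block is the head or the tail of exactly one edge of its tree.
Give the tail sides the lengths in the Claim.
This fixes the scale of each band, and hence the length of its head side.
By (\ref{eq:halve}) and the choice of $a'$, that length is $1+O(\epsilon)$ times the length in the Claim.
So every block receives an acute shape, from a finite set.
Apply Proposition~\ref{prop:block}(3), with $\delta=\epsilon$ for upright blocks and $\delta=-\epsilon$ for inverted ones.
It gives $\theta=-\epsilon f(e)+O(\epsilon^2)$ on a tail side $e$, and $\theta=\epsilon f(e')+O(\epsilon^2)$ on a head side $e'$.

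At the upper port of a band, the component of the corner graph containing $0$ and $1$ is a cycle, of length:
\[(\pi-\vartheta)+\bigl(\pi+\epsilon f(e')+O(\epsilon^2)\bigr)>2\pi\]
At the lower port, it consists of $d+1$ paths from 1 to 0.
Of these, $d$ have length $\pi+\vartheta/d$, and one has length $\pi-\epsilon f(e)+O(\epsilon^2)$.
Any two have total length greater than $2\pi$.

In a fan, give the interior edges ending at $z'_b$ length $R\mu_0^b$, and give each triangle $z_jz'_bz'_{b+1}$ angle $\epsilon/10$ at $z_j$.
These triangles are similar to one another, and they are acute because $\mu_0\cos(\epsilon/10)<1$.
The metric on the adjacent block determines $R$.
Multiply the metrics on all blocks and other bands by one large constant.
Then the isosceles triangles over the lower edges, whose lengths come from $Z$, are acute as well.

An upper vertex of a fan has angle sum at least $\pi-\epsilon/10$.
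Since the $K$ ports are distinct, its link forms a component of the corner graph with a single path from the block, of length at least $\pi+\epsilon/3-O(\epsilon^2)$.
This cycle is longer than $2\pi$.
The lower vertex adds to the corner graph of $Z$ an unbranched path of length at least $K\epsilon/10>2\pi$.
This does not affect (1) and (2) of Proposition~\ref{prop:sheets}.
The remaining components are paths, or cycles of length $2\pi$.
Give the Klein bottles width 1.
This proves (1).

\medskip
\emph{Quasimorphisms.}
Join $o$ by a fixed path to each vertex in its component of $Y_0$, and use these paths to extend $\varphi$ to paths between vertices.
The extension is homotopy invariant, changes sign under reversal, and is additive under concatenation up to bounded error.
Because of the Klein bottles, $\varphi$ vanishes on the conjugacy class of every circle.
Hence it is uniformly bounded on paths that lie in a single circle.

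Let $w$ be a positive word of length $n/2$, with $n=2^r$.
Take $N$, $\tau_0$, $\tau_1$ from Proposition~\ref{prop:sheets}(3).
Write $\approx$ for equality up to an error bounded independently of $w$, $n$, and $t$.
Let $\Phi_t$ be the value of $\varphi$ on the base of $U_0$ in storey $t$, minus its value on the base of $U_1$.

A stretch of a band is a disc whose two ends consist of boundedly many arcs.
So $\varphi$ takes the same value on its two long sides, up to bounded error.
The same is true after restoring boundedly many segments at the ends.
Applied to the fans, this gives:
\[\varphi(w)-\tfrac n2\varphi(c_0)\approx\varphi(\tau_0)-\varphi(\tau_1)\approx\Phi_0\]
The sum of $\varphi$ over the three sides of a large triangle, taken in cyclic order, is bounded.
Add these sums over storey $t<r$, using an orientation of the cylinder.
The bands of degree 1 show that the interior sides cancel, so $\Phi_t$ agrees with the corresponding difference for the two top sides.
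The bands of degree 2 then give $\Phi_t\approx\Phi_{t+1}$.
In storey $r$ each base has $K$ segments, so $\Phi_r\approx0$. Therefore:
\[\bigl|\varphi(w)-\tfrac n2\varphi(c_0)\bigr|\le C\log n\]
for a constant $C$.
Given $g$ of length $l$, let $w$ be the prefix of $ggg\cdots$ of length $n/2$.
Dividing by $n$ and letting $n\to\infty$ proves (2).
\end{proof}

\section{The Example}\label{sec:example}
We now prove the Theorem.
Let $\Gamma:=\mathrm{SL}_3(\Z)$, with a finite presentation whose relators are non-empty reduced words.
Every element of $\Gamma$ is a product of boundedly many elementary matrices \cite{CK}, and each of these is conjugate to its inverse.
So every homogeneous quasimorphism on $\Gamma$ is zero.

Take $Y_0$ and $\hat Y_0$ from Proposition~\ref{prop:spirals}.
Describe the cover by labelling the oriented edges of $Y_0$ with elements of $\Gamma$, with trivial labels on $Z$.
Add the following edges to $Y_0$:
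\begin{itemize}
\item a loop $t$ at $o$ of length 1, with label $t$, for each generator $t$ of $\Gamma$;
\item an edge $\sigma_v$ of length 1 from $o$ to each vertex $v$, including a loop $s:=\sigma_o$;
\item loops $c_{101},\dots,c_J$ at $o$, of the same length as $c_1$, where $J$ is large.
\end{itemize}
Edges of the last two kinds have trivial labels.
Call $c_1,\dots,c_J$ the \emph{letters}.
Consider the following loops, in this order:
\begin{enumerate}
\item[(a)] $s$, $s^{-1}$, and $sc_js$ for $1\le j\le J$;
\item[(b)] $tc_jt^{-1}$ and $t^{-1}c_jt$, for each generator $t$ and $1\le j\le100$;
\item[(c)] the relators of $\Gamma$;
\item[(d)] $\sigma_ve\sigma_{v'}^{-1}u_e$, for each edge $e$ of $Y_0$ from $v$ to $v'$, where $u_e$ is a reduced word representing the inverse of the label of $e$.
\end{enumerate}

To each loop assign a cyclic sequence of five distinct letters, so that no ordered pair of consecutive letters is used twice.
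For the first 102 loops use only $c_1,\dots,c_{100}$.
For $sc_js$ with $j>100$ use only $c_1,\dots,c_{j-1}$.
This can be done one loop at a time.
Suppose $k$ loops have been treated and $M$ letters are available.
A random sequence contains a used pair with probability at most $25k/(M(M-1))$.
This is less than 1 throughout (a).
It is also less than 1 for the other loops when $J$ is large, since their number does not depend on $J$.

For a loop $r$ with letters $x_1,\dots,x_5$, attach a 2--cell along
\[x_1^{l}\,r\,x_1^{l}\,x_2^{2l}\,x_3^{2l}\,x_4^{2l}\,x_5^{2l}\]
where $l$ is large.
Let $Y$ be the resulting finite connected complex, let $G:=\pi_1(Y,o)$, and let $X$ be the universal cover.
The attaching loops have trivial labels.
So the labels define a surjection $G\to\Gamma$, and a connected cover $\hat Y\supset\hat Y_0$.

\medskip
Give each lift of a new cell the metric of a convex Euclidean pentagon, with corners at the five places where one $x_i$ gives way to the next.
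The lifts of the loops $r$ have finitely many lengths.
So finitely many shapes suffice, and for large $l$ they can be taken nearly regular, with all five angles greater than $\pi/2$.

We check the links of $\hat Y$.
By Propositions~\ref{prop:link} and~\ref{prop:spirals}, the links of $\hat Y_0$ have girth at least $2\pi$.
The new edges add isolated points.
The initial and terminal directions of the letters are pairwise at least $3\pi/2$ apart.

First add the link edges given by the corners of the pentagons.
Each joins the terminal direction of one letter to the initial direction of a different one, and no two have the same ends.
A cycle made only of these edges has at least four of them.
Any other new cycle contains one of them and an old path of length at least $3\pi/2$.
So the girth is still at least $2\pi$.

The remaining link edges have length $\pi$.
It is enough to see that each joins directions that are at least $\pi$ apart in the graph built so far.
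This is clear when one direction belongs to an edge $t$ or $\sigma_v$, since it is still isolated and the attaching loops do not backtrack.
A path between the two ends of one letter contains an old path of length at least $3\pi/2$, or at least two corner edges.
Between $e_i^{-1}$ and $e_i'$, use Proposition~\ref{prop:sheets}(2).
In the interior of $e_i$ or $e_i'$, the directions are antipodal.

Thus $X$ is CAT(0), and $Y$ is aspherical.
Since $X$ is locally finite and has finitely many shapes, it is proper, and its metric is bi-Lipschitz equivalent to one lifted from $Y$.
This proves part (1) of the Theorem.

The element $s$ lies in $\pi_1(\hat Y)$, so it acts on $X$ by an isometry.
All link edges at the two ends of the loop $s$ have length $\pi$.
None joins these two ends, since no attaching loop contains $s^{\pm2}$.
So the ends are at least $2\pi$ apart.
The loop therefore lifts to an axis of $s$ that bounds no flat half-plane.
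In a proper CAT(0) space, such an axis is strongly contracting \cite[Theorem~5.4]{BF09}.
This proves part (2).

\medskip
Let $H\subset G$ be the set of elements represented by non-empty positive words in $c_1,\dots,c_{100}$.
The cell of a loop $r$ expresses $r^{-1}$ as a positive word in its five letters.
So $s^{\pm1}\in H$, and $c_j^{-1}=s(sc_js)^{-1}s\in H$ for $j\le100$.
Hence $H$ is a subgroup, and by induction it contains all the letters.
By (d), the group $G$ is generated by $H$ and the loops $t$.
By (b), $H$ is normal, and by (c), $G/H\cong\Gamma$.

Let $\varphi$ be a homogeneous quasimorphism on $G$.
The identity is a non-empty positive word, so Proposition~\ref{prop:spirals}(2) gives $\varphi(c_0)=0$, and then $\varphi|_H=0$.
For $g\in G$ and $h\in H$ we have $(gh)^k\in g^kH$ for all $k$, so $\varphi(gh)=\varphi(g)$.
Thus $\varphi$ descends to $\Gamma$, and is zero.
This proves part (3). \qed

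\medskip
The space $X$ is homogeneous only in the bi-Lipschitz sense, and we do not know whether $G$ is quasi-isometric to a CAT(0) space with a cocompact isometry group.
So the Theorem does not settle the question in \cite{GHPS} of whether every group quasi-isometric to an acylindrically hyperbolic CAT(0) \emph{group} is acylindrically hyperbolic.
It shows that a positive answer would have to use the isometric action of that group, and not only the geometry of its space.
Is there an example in which $X$ is a cube complex?
Is there one in which $G$ is simple?

\end{document}
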